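\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Area}{Area}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp area comparison for complete surfaces]{Sharp area comparison for balls on complete surfaces and Loewner's inequality in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the 1980s Gromov conjectured that a uniformly contractible manifold contains, for every radius, balls whose volumes reach or approach the Euclidean value. Guth later proposed a hyperbolic counterpart for closed manifolds. We prove both conjectures in dimension two, with their sharp constants. The same argument shows that Loewner's systolic inequality holds on every closed surface other than the sphere and the projective plane. For non-compact surfaces we prove a comparison theorem for quadrilaterals. It implies that if all $r$-balls of a complete simply connected surface have area at most $(1-\e)\pi r^2$, then all distance circles have diameter at most $90r/\sqrt{\e}$.
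\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $S$ be a complete connected Riemannian surface without boundary, orientable or not. For $x\in S$ and $r>0$ write $V(x,r)$ for the area of the open ball of radius $r$ about a lift of $x$ in the universal cover of $S$, and put
\begin{equation*}
V_S(r)=\sup_{x\in S}V(x,r).
\end{equation*}
In constant curvature $0$ and $\kappa<0$ this quantity is, respectively,
\begin{equation*}
V_0(r)=\pi r^2,\qquad V_\kappa(r)=\frac{2\pi}{|\kappa|}\Big(\cosh\big(r\sqrt{|\kappa|}\,\big)-1\Big).
\end{equation*}
If $S$ has curvature $K\ge\kappa$, then $V_S(r)\le V_\kappa(r)$ by Bishop's inequality. An upper bound for $V_S(r)$ at a single radius is therefore a weak, macroscopic form of a lower curvature bound.

Gromov \cite{Gr2} conjectured, in every dimension, that the supremum of the volumes of the $r$-balls in a complete uniformly contractible manifold is at least the Euclidean value. For universal covers of tori this is known as the generalized Geroch conjecture \cite{Gu1}. For surfaces Gromov obtained the constant $3$ in place of $\pi$, see \cite[\S5.2]{Gr1} and \cite{Gr2}. Guth \cite{Gu2} proved the conjecture up to a factor depending on the dimension.

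Guth also proposed a hyperbolic version, the macroscopic Schoen conjecture (see \cite{Gu2}, \cite{BK}). For a closed surface with Euler characteristic $\chi(S)<0$ it predicts that $\Area(S)<2\pi|\chi(S)|$ forces $V_S(r)>V_{-1}(r)$ for all $r$. For $r$ small or large enough, depending on the metric, this follows from the Gauss--Bonnet formula and from Katok's entropy inequality \cite{Kat}, respectively. Karam \cite{Kar} proved $V_S(r)\ge V_{-1}(r)$ for $r\ge1$ under the stronger hypothesis $\Area(S)\le\delta|\chi(S)|$, with a small universal $\delta>0$.

The purpose of this paper is to settle both conjectures for surfaces.

\begin{theorem}\label{t:a}
Let $S$ be a complete Riemannian surface whose fundamental group is infinite and finitely generated. Put $\kappa=2\pi\chi(S)/\Area(S)$, with $\kappa=0$ if the area is infinite. Then
\begin{equation}\label{eq:a}
V_S(r)\ge V_\kappa(r)\qquad\text{for every } r>0.
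\end{equation}
If $S$ is closed, equality holds for some $r$ if and only if $S$ has constant curvature.
\end{theorem}

The proof also yields a bound for the systole $\sys(S)$, the length of a shortest homotopically nontrivial closed curve.

\begin{theorem}\label{t:b}
Every closed Riemannian surface $S$ with $\chi=\chi(S)<0$ satisfies
\begin{equation}\label{eq:b}
\frac{\sys(S)^2}{\Area(S)}\le\frac{2\arccosh^2(1+|\chi|)}{\pi|\chi|}<\frac2{\sqrt3}.
\end{equation}
\end{theorem}

The constant $2/\sqrt3$ is Loewner's optimal bound for the torus, and the optimal bound for the Klein bottle is the smaller number $\pi/\sqrt8$ \cite{Ba}. Hence Loewner's inequality holds on every closed surface other than the sphere and the projective plane. Gromov \cite[\S5.2]{Gr1} had obtained $4/3$ for these surfaces. Katz and Sabourau proved Loewner's inequality for hyperelliptic surfaces \cite{KS2}, for orientable surfaces of genus at least $20$ \cite{KS1} and in non-positive curvature \cite{KS3}. Li and Su \cite{LS} lowered $20$ to $18$. To our knowledge the genera $3$ to $17$ had remained open.

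We turn to simply connected surfaces. A \emph{distance circle} is the boundary of a connected component of the complement of a closed ball of positive radius. The \emph{Urysohn $1$-width} of $S$ is the infimum of the numbers $w$ such that $S$ has an open cover by sets of diameter at most $w$, no three of which have a common point.

\begin{theorem}\label{t:c}
Let $S$ be a complete simply connected Riemannian surface, and suppose that $V_S(r)\le(1-\e)\pi r^2$ for some $r>0$ and $0<\e<1$. Then every distance circle $\omega$ of $S$ satisfies
\begin{equation}\label{eq:c}
\diam\omega\le\frac{90\,r}{\sqrt\e},
\end{equation}
and the Urysohn $1$-width of $S$ obeys the same bound.
\end{theorem}

Recall that $S$ is \emph{uniformly contractible} if for each $R$ there is an $R'$ such that every ball of radius $R$ can be contracted inside the concentric ball of radius $R'$. Gromov's conjecture is a consequence of Theorem \ref{t:c} and its proof.

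\begin{theorem}\label{t:d}
If a complete Riemannian surface $S$ is uniformly contractible or has infinite fundamental group, then $V_S(r)\ge\pi r^2$ for every $r>0$.
\end{theorem}

Surfaces of constant curvature show that Theorems \ref{t:a} and \ref{t:d} are sharp. On the unit sphere one may take $\e\sim r^2/12$ as $r\to0$, so the exponent of $\e$ in \eqref{eq:c} is optimal. We make no such claim for the constant $90$ or for \eqref{eq:b}.

Our treatment of complete surfaces resembles the way in which Buser and Rodr\'iguez \cite{BR} removed compactness from the collar theorem. They cut out simply connected quadrilaterals with minimizing geodesics, and they reduce the global statement to one inequality between the two dimensions of a quadrilateral \cite[Lemma 3.10]{BR}. They also show that distance circles are simple closed curves for every radius. Our reduction is similar, and their theorem on distance circles provides the fourth side of our quadrilaterals.

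The quadrilateral inequality in \cite{BR} comes from Toponogov's theorem, which is not available under a macroscopic bound. Ours is proved in Section \ref{sec:Comparison}. As in the work of Loewner and Katok, we average over the geodesics of a conformal metric of constant curvature. The additional point is to weight \emph{both} endpoints of each geodesic segment by the conformal factor.

Section \ref{sec:Proofab} contains the proofs of Theorems \ref{t:a} and \ref{t:b}, and Section \ref{sec:Proofcd} those of Theorems \ref{t:c} and \ref{t:d}. Section \ref{sec:Improvements} refines Theorem \ref{t:b}.

\section{Background and technical results}\label{sec:Background}

Metrics are smooth. We denote the metric of $S$ by $g$, and distances and diameters in $S$ always refer to $g$. The Euclidean area of a set $U\subset\CC$ is $|U|$, and $\DD$ is the open unit disk.

\begin{lemma}\label{l:unif}
Let $S$ be complete, of finite area and with finitely generated fundamental group. Suppose that either $\chi(S)<0$, or $S$ is closed and $\chi(S)=0$. Put $k=1$ in the first case and $k=0$ in the second. Then $g=\rho^2h$, where $\rho>0$ is smooth and $h$ is a complete metric of curvature $-k^2$ and finite area $A_h$. If $k=1$, then $A_h=2\pi|\chi(S)|$. Every $h$-geodesic ray has infinite $g$-length.
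\end{lemma}

\begin{proof}
The uniformization theorem provides $h$. If $k=1$, each end of $(S,h)$ is a cusp or a funnel. A funnel is conformally a flat half-open cylinder of finite height. Since $g$ has finite area, the Cauchy--Schwarz inequality would give a generating line of this cylinder with finite $g$-length, contrary to completeness. So all ends are cusps, and the Gauss--Bonnet formula gives $A_h$. Finally, a curve of finite $g$-length converges to a point of $S$, which an $h$-geodesic ray cannot do.
\end{proof}

\begin{theorem}[{\cite[Theorem 8.1]{BR}}]\label{t:BR}
Consider a complete orientable Riemannian surface $M$ of genus zero, bounded by one simple closed curve. Let $t>0$, and let $Z$ be the set of points at distance less than $t$ from $\partial M$. Then each connected component of $M\setminus\overline Z$ is bounded by a simple closed Lipschitz curve.
\end{theorem}

\begin{corollary}\label{c:circle}
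On a complete simply connected surface every distance circle is a simple closed curve.
\end{corollary}

\begin{proof}
Remove a small open geodesic disk about the center of the ball, and apply Theorem \ref{t:BR} to the remaining surface.
\end{proof}

We shall use two classical estimates for a univalent function $G$ on a disk $\{|z-z_0|<R\}$, see \cite[Chapter 1]{Po}:
\begin{equation}\label{eq:Koebe}
\Big|\frac{G''(z_0)}{G'(z_0)}\Big|\le\frac4R,\qquad
|G'(z)|\ge\frac{1-s}{(1+s)^3}\,|G'(z_0)|\quad\text{for } |z-z_0|\le sR,\ s<1.
\end{equation}

\begin{lemma}\label{l:distortion}
Let $G$ be a univalent map of the square $(-\frac12,\frac12)\times(0,1)\subset\CC$ into $\DD$. Suppose that $G(i/2)=0$ and that $|G|$ tends to $1$ at each point of $(-\frac12,\frac12)$. Then $|G'|\ge1/20$ on the disk $\Delta=\{|z-i/2|<1/8\}$.
\end{lemma}

\begin{proof}
By reflection, $G$ extends holomorphically to $(-\frac12,\frac12)\times(-\frac12,1)$. The extension sends the part above the real axis injectively into $\DD$, and the part below injectively into $\CC\setminus\overline\DD$. It is also injective on the real segment. Indeed, if two real points had the same image, then by the open mapping theorem some point of $\DD$ would have two preimages. So the extension is univalent.

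Each point $iy$ with $0\le y\le\frac12$ is the center of a disk of radius $\frac12$ in the extended domain. By \eqref{eq:Koebe}, $|G''/G'|\le8$ at these points, whence
\begin{equation*}
1=|G(0)-G(i/2)|\le|G'(i/2)|\int_0^{1/2}e^{8y}\,dy\le7\,|G'(i/2)|.
\end{equation*}
The second estimate in \eqref{eq:Koebe}, with $R=\frac12$ and $s=\frac14$, now gives $|G'|\ge0.384/7>1/20$ on $\Delta$.
\end{proof}

The last lemma of this section will be applied along straight lines in a conformal chart.

\begin{lemma}\label{l:line}
Let $J\subset\RR$ be an open interval and let $\sigma:J\to(0,\infty)$ be continuous and integrable. Let $\psi:J\to[0,1]$ be $L$-Lipschitz and vanish within distance $1$ of each finite endpoint of $J$. Put $T(u,v)=\big|\int_u^v\sigma\big|$ and $P=\{(u,v)\in J^2\mid 0<|u-v|<1\}$. Then
\begin{equation}\label{eq:line}
\iint_P\psi(u)^2\,\frac{\sigma(u)}{\sigma(v)}\,T(u,v)\,du\,dv\ \ge\ \int_J\psi^2\sigma-\frac25L^2\int_J\sigma .
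\end{equation}
\end{lemma}

\begin{proof}
Extend $\psi$ and $\sigma$ by zero to $\RR$; then $\psi$ is still $L$-Lipschitz. We write arguments as subscripts and set
\begin{equation*}
X=\sigma_u\psi_u-\sigma_v\psi_v,\qquad Y=(1-|u-v|)(\psi_u-\psi_v).
\end{equation*}
After symmetrizing in $u$ and $v$, the left-hand side of \eqref{eq:line} becomes
\begin{equation}\label{eq:split}
\iint_PT\,\psi_u\psi_v+\iint_P\frac{TX^2}{2\sigma_u\sigma_v}.
\end{equation}

For $w\in J$ let $D_w=\{(u,v)\in\RR^2\mid u<w<v,\ v-u<1\}$. This is a triangle of area $\frac12$, and the integral of $(w-u)(v-w)$ over it is $\frac1{24}$. By Fubini's theorem the first term of \eqref{eq:split} equals $2\int_J\sigma_w\big(\iint_{D_w}\psi_u\psi_v\big)\,dw$. We insert
\begin{equation*}
\psi_u\psi_v=\psi_w^2+\psi_w(\psi_u-\psi_w)+\psi_w(\psi_v-\psi_w)+(\psi_u-\psi_w)(\psi_v-\psi_w).
\end{equation*}
All resulting integrals converge absolutely. The first summand contributes $\int\psi^2\sigma$, and the last at least $-\frac1{12}L^2\int\sigma$. The two middle ones contribute
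\begin{equation*}
2\iint_{|u-w|<1}(1-|u-w|)\,\sigma_w\psi_w(\psi_u-\psi_w)\,du\,dw=-\iint_PXY .
\end{equation*}
Here we symmetrized again, and used that two points at distance less than $1$ both lie in $J$ as soon as $\psi$ is positive at one of them.

Completing the square, and using $s(1-s)^2\le\frac4{27}$ on $[0,1]$, we get
\begin{equation*}
\frac{TX^2}{2\sigma_u\sigma_v}-XY\ge-\frac{\sigma_u\sigma_vY^2}{2T}\ge-\frac2{27}L^2\,\frac{\sigma_u\sigma_v|u-v|}{T}.
\end{equation*}
It remains to integrate the last fraction. Put $\alpha_w=\int_{w-1}^w\sigma$ and $\beta_w=\int_w^{w+1}\sigma$. The substitution $\xi=\int_u^w\sigma$, $\eta=\int_w^v\sigma$ gives
\begin{align*}
\iint_P\frac{\sigma_u\sigma_v|u-v|}{T}
&=2\int_J\iint_{D_w\cap P}\frac{\sigma_u\sigma_v}{T}\,du\,dv\,dw
\le2\int_J\int_0^{\alpha_w}\!\!\int_0^{\beta_w}\frac{d\eta\,d\xi}{\xi+\eta}\,dw\\
&\le2\int_J(\alpha_w+\beta_w)\,dw\le4\int_J\sigma .
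\end{align*}
For the second inequality, note that the integral of $1/(\xi+\eta)$ over the triangle $\{\xi,\eta>0,\ \xi+\eta<c\}$ equals $c$. Since $\frac1{12}+\frac8{27}<\frac25$, the lemma follows.
\end{proof}

\section{Comparison arguments}\label{sec:Comparison}

We begin with surfaces of finite area. For $x,y\in S$ let $N_r(x,y)$ be the number of homotopy classes of paths from $x$ to $y$ that contain a path of $g$-length less than $r$. This function is symmetric. It counts the lifts of $y$ in the $r$-ball about a lift of $x$.

\begin{proposition}\label{p:global}
Let $S$, $k$ and $g=\rho^2h$ be as in Lemma \ref{l:unif}, and put $m=A_h^{-1}\int_S\rho\,dA_h$. Then $m^2\le\Area(S)/A_h$, and for every $r>0$
\begin{equation}\label{eq:global}
I(r):=\int_S\int_SN_r(x,y)\,\rho(x)\rho(y)\,dA_h(x)\,dA_h(y)\ \ge\ A_h\,V_{-k^2/m^2}(r).
\end{equation}
\end{proposition}

\begin{proof}
The bound on $m$ is the Cauchy--Schwarz inequality.

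Let $\phi_t$ be the geodesic flow on the unit tangent bundle of $(S,h)$. It preserves the Liouville measure $\lambda$, whose total mass is $2\pi A_h$. We regard $\rho$ as a function on this bundle. For a unit vector $v$ and $u\ge0$ define $\tau(v,u)$ by
\begin{equation*}
\int_0^{\tau(v,u)}\rho(\phi_tv)\,dt=u.
\end{equation*}
This is possible because $h$-geodesic rays have infinite $g$-length. We first check the Kac-type identity
\begin{equation}\label{eq:Kac}
\int\rho(v)\,\tau(v,u)\,d\lambda(v)=2\pi A_h\,u .
\end{equation}
Writing $\mathbf 1[\,\cdot\,]$ for an indicator and substituting $w=\phi_tv$, we see that the left-hand side equals
\begin{multline*}
\int_0^\infty\!\!\int\rho(v)\,\mathbf 1\Big[\int_0^t\rho(\phi_sv)\,ds<u\Big]\,d\lambda(v)\,dt\\
=\int\!\!\int_0^\infty\rho(\phi_{-t}w)\,\mathbf 1\Big[\int_0^t\rho(\phi_{-s}w)\,ds<u\Big]\,dt\,d\lambda(w).
\end{multline*}
The last inner integral is $u$ for every $w$, which proves \eqref{eq:Kac}.

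For fixed $x$, the number $\int_SN_r(x,y)\rho(y)\,dA_h(y)$ is the integral of $\rho\,dA_h$ over the $g$-ball of radius $r$ about a lift $\tilde x$. The universal cover has global polar coordinates for $h$ at $\tilde x$. Their area element is $j(t)\,dt\,d\theta$, where $j(t)=t$ if $k=0$ and $j(t)=\sinh t$ if $k=1$. The $g$-ball contains the radial segment $0\le t<\tau(v,r)$ in each direction $v$. Hence
\begin{equation*}
I(r)\ge\int\rho(v)\int_0^{\tau(v,r)}\rho(\phi_tv)\,j(t)\,dt\,d\lambda(v)
=\int_0^r\!\!\int j\big(\tau(v,u)\big)\,\rho(v)\,d\lambda(v)\,du .
\end{equation*}
The measure $\rho\,d\lambda$ has mass $2\pi A_hm$. By \eqref{eq:Kac}, the mean of $\tau(\cdot,u)$ for this measure is $u/m$. As $j$ is convex on $[0,\infty)$, Jensen's inequality yields
\begin{equation*}
I(r)\ge2\pi A_h\,m\int_0^rj(u/m)\,du=A_h\,V_{-k^2/m^2}(r).\qedhere
\end{equation*}
\end{proof}

On a general complete surface there is no finite invariant measure to average over, so we need a local version. In the rest of this section $S$ is complete and simply connected, and we use the convention $\dist(x,\emptyset)=\infty$.

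\begin{proposition}\label{p:local}
Let $\Omega\subset S$ be an open set, identified conformally with a bounded open set $U\subset\CC$. Let $\psi:\Omega\to[0,1]$ be $L$-Lipschitz for the distance of $S$, and suppose that $\psi(x)=0$ whenever $\dist(x,S\setminus\Omega)\le r$. Then, with $dx$ the Euclidean area element of $U$,
\begin{equation}\label{eq:local}
\int_U\psi(x)^2\,V(x,r)\,dx\ \ge\ \pi r^2\Big(\int_U\psi^2\,dx-\frac25L^2r^2|U|\Big).
\end{equation}
\end{proposition}

\begin{proof}
After scaling $g$ we may take $r=1$. Write $g=\rho^2|dz|^2$ on $U$. A \emph{chord} is a connected component of the intersection of $U$ with a straight line. On a chord let $t$ be the Euclidean arc length and $u\in J$ the $g$-arc length. Then $dt=\sigma\,du$ with $\sigma=1/\rho$, and $\int_J\sigma$ is the Euclidean length of the chord.

Suppose that $J$ has a finite endpoint. By completeness, the corresponding end of the chord converges to a point of $S$. This point is not in $\Omega$, because the endpoints of a chord are not in $U$. So $\psi$, as a function of $u$, satisfies the hypotheses of Lemma \ref{l:line}.

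Let $\Pi$ be the set of pairs $(x,y)$ that lie on a common chord and span a segment of $g$-length less than $1$. The left-hand side of \eqref{eq:local} is at least
\begin{equation}\label{eq:pairs}
\iint_\Pi\psi(x)^2\rho(y)^2\,dx\,dy .
\end{equation}
Let $d\ell=dp\,d\theta$, with $p\in\RR$ and $0\le\theta<\pi$, be the invariant measure on lines. If $t,t'$ are the positions of $x,y$ on the line through them, polar coordinates give $dx\,dy=|t-t'|\,dt\,dt'\,d\ell$. The contribution of one chord to \eqref{eq:pairs} is thus exactly the left-hand side of \eqref{eq:line}.

We apply Lemma \ref{l:line}, sum over the chords of each line and integrate over all lines. Since $\int\!\int_{\ell\cap U}F\,dt\,d\ell=\pi\int_UF\,dx$ for $F\ge0$, the result is \eqref{eq:local}.
\end{proof}

\begin{corollary}\label{c:decay}
Suppose that $V_S(r)\le(1-\e)\pi r^2$ with $0<\e<1$, and let $\Omega$ and $U$ be as in Proposition \ref{p:local}. Then
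\begin{equation}\label{eq:decay}
\big|\{x\in U\mid\dist(x,S\setminus\Omega)>15r/\sqrt\e\,\}\big|\le10^{-5}\,|U|.
\end{equation}
Moreover, $S$ is conformally equivalent to $\CC$ or to the Riemann sphere.
\end{corollary}

\begin{proof}
Put $d(x)=\dist(x,S\setminus\Omega)$ and $U_a=\{x\in U\mid d(x)>a\}$ for $a\ge0$. We apply Proposition \ref{p:local} to the open set $U_a$, with
\begin{equation*}
L=\frac{\sqrt\e}{2r},\qquad\psi=\min\big\{1,\ L\max\{0,\,d-a-r\}\big\}.
\end{equation*}
It gives $\e\int_{U_a}\psi^2\le\frac25L^2r^2|U_a|=\frac\e{10}|U_a|$. Since $r+1/L\le3r/\sqrt\e$, we have $\psi=1$ on $U_{a+3r/\sqrt\e}$, and so
\begin{equation*}
|U_{a+3r/\sqrt\e}|\le\tfrac1{10}|U_a|.
\end{equation*}
Five such steps, starting from $U_0=U$, prove \eqref{eq:decay}.

For $\Omega=S$ the left-hand side of \eqref{eq:decay} would be $|U|$. Hence $S$ is not conformally a disk, and the uniformization theorem leaves the two stated possibilities.
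\end{proof}

By a \emph{quadrilateral} we mean a closed topological disk in $S$ whose boundary is divided into four arcs, called its sides. The next lemma is analogous to \cite[Lemma 3.10]{BR}. Its distances are measured in $S$.

\begin{lemma}\label{l:quad}
Suppose that $V_S(r)\le(1-\e)\pi r^2$ with $0<\e<1$. Then every quadrilateral in $S$, with consecutive sides $a_1,a_2,a_3,a_4$, satisfies
\begin{equation*}
\min\big\{\dist(a_1,a_3),\ \dist(a_2,a_4)\big\}\le\frac{30\,r}{\sqrt\e}.
\end{equation*}
\end{lemma}

\begin{proof}
By Corollary \ref{c:decay} we may identify $S$ with $\CC$ or with the Riemann sphere $\widehat\CC$. There is a homeomorphism $f$ from a closed Euclidean rectangle onto the quadrilateral that is conformal in the interior and takes sides to sides. After a similarity the rectangle is $[-b,b]\times[0,1]$ with $b\ge\frac12$. Let $E$ and $F$ be the images of its lower and upper sides. We show that $\dist(E,F)\le30r/\sqrt\e$.

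As $E$ is a Jordan arc, there is a conformal map $\Phi$ of $\widehat\CC\setminus E$ onto $\DD$ with $\Phi(f(i/2))=0$. It identifies $\Omega=S\setminus E$ with $\DD$, or with $\DD$ minus a point. The restriction $G$ of $\Phi\circ f$ to the square $(-\frac12,\frac12)\times(0,1)$ satisfies the hypotheses of Lemma \ref{l:distortion}. With $\Delta$ as in that lemma, put
\begin{equation*}
\Delta_E=\{z\in\Delta\mid\dist(f(z),E)>15r/\sqrt\e\,\}.
\end{equation*}
Lemma \ref{l:distortion} and \eqref{eq:decay} give
\begin{equation*}
|\Delta_E|\le400\,|G(\Delta_E)|\le\frac{\pi}{250}<\frac\pi{128}=\frac12|\Delta|.
\end{equation*}
Rotating the rectangle by $\pi$ about $i/2$, we obtain the same estimate for the set $\Delta_F$ defined with $F$ in place of $E$. So some $z\in\Delta$ lies in neither set, and $f(z)$ is within distance $15r/\sqrt\e$ of both $E$ and $F$.
\end{proof}

\section{Proof of Theorems \ref{t:a} and \ref{t:b}}\label{sec:Proofab}

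\begin{proof}[Proof of Theorem \ref{t:a}]
Since the fundamental group is infinite, $\chi(S)\le0$. If $\kappa=0$ and $S$ is not closed, the statement is part of Theorem \ref{t:d}, whose proof does not use the present section. In all other cases Lemma \ref{l:unif} applies.

We have $V(x,r)=\int_SN_r(x,y)\rho(y)^2\,dA_h(y)$. Integrating over $x$ and using the symmetry of $N_r$, we get
\begin{equation}\label{eq:mean}
\int_SV(x,r)\,dA_h(x)=I(r)+\frac12\int_S\int_SN_r(x,y)\big(\rho(x)-\rho(y)\big)^2\,dA_h(x)\,dA_h(y).
\end{equation}
By Proposition \ref{p:global} it follows that $V_S(r)\ge V_{-k^2/m^2}(r)$. For $k=0$ this is \eqref{eq:a}. For $k=1$ we have $1/m^2\ge A_h/\Area(S)=|\kappa|$. Since $V_\kappa(r)$ increases with $|\kappa|$, we again obtain \eqref{eq:a}.

If equality holds, the last integral in \eqref{eq:mean} vanishes. Then $\rho(x)=\rho(y)$ whenever $\dist(x,y)<r$, so $\rho$ is constant and $g$ has constant curvature. The converse follows from the Gauss--Bonnet formula.
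\end{proof}

\begin{proof}[Proof of Theorem \ref{t:b}]
Take $r=\frac12\sys(S)$. Two non-homotopic paths from $x$ to $y$ of length less than $r$ would form a nontrivial loop shorter than the systole. Thus $N_r\le1$, and \eqref{eq:global} gives
\begin{equation*}
2\pi m^2A_h\big(\cosh(r/m)-1\big)\le I(r)\le\Big(\int_S\rho\,dA_h\Big)^2=m^2A_h^2 .
\end{equation*}
As $A_h=2\pi|\chi|$, this means that
\begin{equation}\label{eq:sysm}
\sys(S)\le2m\arccosh(1+|\chi|).
\end{equation}
The first inequality in \eqref{eq:b} now follows from $m^2\le\Area(S)/(2\pi|\chi|)$.

The function $a^2/(\cosh a-1)$ decreases for $a>0$, so the middle term of \eqref{eq:b} decreases with $|\chi|$. For $|\chi|=1$ it equals $1.104\ldots$, which is less than $2/\sqrt3=1.154\ldots$
\end{proof}

\section{Proof of Theorems \ref{t:c} and \ref{t:d}}\label{sec:Proofcd}

\begin{proof}[Proof of Theorem \ref{t:c}]
Put $W=30r/\sqrt\e$. Let $\omega$ be a distance circle belonging to the ball with center $o$ and radius $t$. All its points have distance $t$ from $o$. Suppose that $p,q\in\omega$ satisfy $\dist(p,q)>3W$, and put $s=\frac13\dist(p,q)$. Then $W<s<t$.

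Choose minimizing geodesics $\gamma_p$ and $\gamma_q$ from $o$ to $p$ and $q$. Since they are minimizing, have the same length and end at different points, they meet only at $o$. They meet $\omega$ only at $p$ and $q$. By Corollary \ref{c:circle} there is a simple arc $a_1\subset\omega$ from $p$ to $q$. Thus $\gamma_p\cup a_1\cup\gamma_q$ is a simple closed curve, and it bounds a closed disk in $S$.

Let $p'\in\gamma_p$ and $q'\in\gamma_q$ be the points at distance $t-s$ from $o$. We make the disk a quadrilateral with vertices $p,q,q',p'$. Its sides are $a_1$, the segment $a_2$ from $q$ to $q'$, the broken geodesic $a_3$ from $q'$ through $o$ to $p'$, and the segment $a_4$ from $p'$ to $p$. Comparing distances to $o$ gives $\dist(a_1,a_3)\ge s>W$. The triangle inequality gives
\begin{equation*}
\dist(a_2,a_4)\ge\dist(p,q)-2s=s>W.
\end{equation*}
This contradicts Lemma \ref{l:quad} and proves \eqref{eq:c}.

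For the width, fix $o\in S$ and $\delta>0$. Cover $S$ by the connected components of the open sets
\begin{equation*}
Z_n=\{x\in S\mid(n-1)\delta<\dist(x,o)<(n+1)\delta\},\qquad n=0,1,2,\dots
\end{equation*}
No point lies in three of these components. The sets $Z_0$ and $Z_1$ have diameter at most $4\delta$. For $n\ge2$, a component of $Z_n$ lies in a single component $\Omega$ of $\{x\mid\dist(x,o)>(n-1)\delta\}$. From each of its points, a minimizing geodesic to $o$ reaches the distance circle $\partial\Omega$ within length $2\delta$. So its diameter is at most $3W+4\delta$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:d}]
Suppose that $V_S(r)\le(1-\e)\pi r^2$ for some $r>0$ and $0<\e<1$.

Let $S$ first be uniformly contractible. Then it is homeomorphic to the plane. Fix $o\in S$, and let $\omega_t$ be the boundary of the unbounded component of the complement of the closed $t$-ball about $o$. By Corollary \ref{c:circle} this is a simple closed curve. The unbounded component is its exterior, so $o$ lies in its interior. By Theorem \ref{t:c} and uniform contractibility, $\omega_t$ can be contracted within a distance $R'$ of itself that does not depend on $t$. Every contraction of $\omega_t$ passes through $o$. Hence $t\le R'$ for all $t$, which is absurd.

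Now let $S$ have infinite fundamental group. Its universal cover is not compact, so by Corollary \ref{c:decay} we may identify it conformally with $\CC$. There is a nontrivial orientation-preserving deck transformation. Having no fixed point, it is a translation, and we may take it to be $z\mapsto z+1$. Balls of the lifted metric are relatively compact, so
\begin{equation*}
\dist(\RR,\RR+iH)=\dist([0,1],\RR+iH)\longrightarrow\infty\qquad(H\to\infty).
\end{equation*}
Fix $H$ so that this distance exceeds $30r/\sqrt\e$. For large $n$ the two vertical sides of the rectangle $[0,n]\times[0,H]$ are also more than $30r/\sqrt\e$ apart. This contradicts Lemma \ref{l:quad}.
\end{proof}

\section{Improvements of Theorem \ref{t:b}}\label{sec:Improvements}

We record two refinements. Since $m^2A_h=\Area(S)-\int_S(\rho-m)^2\,dA_h$, inequality \eqref{eq:sysm} contains a remainder term that measures the deviation from constant curvature.

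\begin{theorem}\label{t:b2}
Let $S$ be closed with $\chi=\chi(S)<0$. Write $g=\rho^2h$ with $h$ hyperbolic, and let $m$ be the $h$-mean of $\rho$. Then
\begin{equation*}
\Area(S)-\frac{\pi|\chi|}{2\arccosh^2(1+|\chi|)}\,\sys(S)^2\ \ge\ \int_S(\rho-m)^2\,dA_h .
\end{equation*}
\end{theorem}

Larger radii give a count of short loops.

\begin{theorem}\label{t:b3}
Let $S$ be closed with $\chi=\chi(S)<0$, and let $\kappa=2\pi\chi/\Area(S)$. For every $r>0$ there is a point $x\in S$ such that at least
\begin{equation*}
\frac{\cosh\big(r\sqrt{|\kappa|}\,\big)-1}{|\chi|}
\end{equation*}
elements of $\pi_1(S,x)$, counting the identity, are represented by loops of length less than $2r$.
\end{theorem}

\begin{proof}
Choose $x,y$ for which $N=N_r(x,y)$ is maximal. Then $I(r)\le Nm^2A_h^2$, and \eqref{eq:global} together with $1/m^2\ge|\kappa|$ shows that $N$ is at least the stated number. Take $N$ pairwise non-homotopic paths of length less than $r$ from $x$ to $y$, and follow each of them by the reverse of the first.
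\end{proof}

\begin{remark}
We close by comparing our results with some neighboring ones.

As $r\to\infty$, Theorem \ref{t:a} gives back Katok's lower bound for the volume entropy \cite{Kat}. For tori it gives the two-dimensional case of the asymptotic volume inequality of Burago and Ivanov \cite{BI}. As the genus tends to infinity, \eqref{eq:b} has the same leading term as the asymptotic bound of Katz and Sabourau \cite{KS1}. What is new in both cases is the validity at every radius and in every genus.

Guth \cite{Gu3} and Papasoglu \cite{Pa} bound the Urysohn width in every dimension and without topological hypotheses. They assume that the volumes of $r$-balls are below a small multiple of the Euclidean value. Theorem \ref{t:c} reaches the Euclidean threshold, but only for simply connected surfaces. The passage from level sets of a distance function to the width is a familiar one, see \cite[Appendix 1]{Gr1} and \cite[\S10]{GL}.

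Our proofs depend on uniformization. They do not address the conjectures of Gromov and Guth in dimension three or higher.
\end{remark}

\begin{thebibliography}{KS3}

\bibitem[BK]{BK} F. Balacheff and S. Karam, \emph{Macroscopic Schoen conjecture for manifolds with nonzero simplicial volume}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[Ba]{Ba} C. Bavard, \emph{In\'egalit\'e isosystolique pour la bouteille de Klein}, Math. Ann. \textbf{274} (1986).

\bibitem[BI]{BI} D. Burago and S. Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem[BR]{BR} P. Buser and J. M. Rodr\'iguez, \emph{Toponogov comparison and the collar theorem for complete surfaces with an appendix on the level sets of distance functions}, arXiv:2507.00104.

\bibitem[Gr1]{Gr1} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem[Gr2]{Gr2} M. Gromov, \emph{Large Riemannian manifolds}, in: Curvature and Topology of Riemannian Manifolds, Lecture Notes in Math. \textbf{1201}, Springer, 1986.

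\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem[Gu1]{Gu1} L. Guth, \emph{Metaphors in systolic geometry}, Proc. Internat. Congress of Mathematicians (Hyderabad, 2010), Vol. II.

\bibitem[Gu2]{Gu2} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. \textbf{173} (2011).

\bibitem[Gu3]{Gu3} L. Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. \textbf{9} (2017).

\bibitem[Kar]{Kar} S. Karam, \emph{Growth of balls in the universal cover of surfaces and graphs}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[Kat]{Kat} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems \textbf{2} (1982).

\bibitem[KS1]{KS1} M. Katz and S. Sabourau, \emph{Entropy of systolically extremal surfaces and asymptotic bounds}, Ergodic Theory Dynam. Systems \textbf{25} (2005).

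\bibitem[KS2]{KS2} M. Katz and S. Sabourau, \emph{Hyperelliptic surfaces are Loewner}, Proc. Amer. Math. Soc. \textbf{134} (2006).

\bibitem[KS3]{KS3} M. Katz and S. Sabourau, \emph{Nonpositively curved surfaces are Loewner}, J. Geom. Anal. \textbf{34} (2024).

\bibitem[LS]{LS} Q. Li and W. Su, \emph{Every closed surface of genus at least 18 is Loewner}, preprint, 2024.

\bibitem[Pa]{Pa} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[Po]{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\end{thebibliography}

\end{document}
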